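\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{coro}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\zero}{\mathbf 0}

\begin{document}

\title[Highways and byways]{Highways and byways in first passage percolation\\ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hammersley and Welsh asked how many edges serve infinitely many of the geodesics that leave the origin in first passage percolation. We show that on $\Z^d$, for every $d\ge2$, these highways have density zero: up to logarithmic factors, they cover at most a fraction $n^{-(d-1)/(d+1)}$ of the box of radius $n$. The bound holds for geodesics from an arbitrary set, and for every passage time distribution that is useful in the sense of van den Berg and Kesten, in particular for every continuous one. No moment condition and no property of the limit shape is needed.
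\end{abstract}

\maketitle

\section{Introduction}

Think of the origin of $\Z^d$ as a {\it town} from which goods are sent to every other vertex. Crossing an edge $e$ takes a time $\tau(e)$, these times are i.i.d.\ with distribution $F$, and each delivery follows a quickest path, or geodesic. Some edges serve only finitely many destinations. Others serve infinitely many, and they make up the semi-infinite geodesics from the origin. In 1965 Hammersley and Welsh \cite{HW} named them {\it byways} and {\it highways}, and asked how the number of highways crossing a large circle grows with its radius. Are highways rare, and if so, how rare? We prove that in every dimension their density decays at least like $n^{-(d-1)/(d+1)}$, up to logarithms. This requires only that the smallest passage time be subcritical, and it fails when that time is supercritical. The precise statements are Theorems \ref{thm1} and \ref{thm2}.

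The earlier answers concern the plane. Ahlberg, Hanson and Hoffman \cite{AHH} proved that planar highways have density zero, without a rate. Dembin, Elboim and Peled \cite{DEP1} bounded the density by a negative power of $n$ when $F$ is absolutely continuous and has an exponential moment. A proof that there are no bi-infinite geodesics in the plane, which also implies zero density, has recently been announced \cite{O}. For $d\ge3$ we are not aware of an earlier proof that the highways from the origin have density zero. Three results come close. Brito, Damron and Hanson \cite{BDH} showed, without a rate, that translation invariant limits of point-to-hyperplane geodesics contain no bi-infinite path. Alexander \cite{A} estimated the density of geodesic rays with a given direction, under unproved hypotheses on fluctuations and curvature. Finally, \cite{DEP2} bounds the number of edges that one given geodesic is likely to use. Our bound is unconditional in all dimensions, and in the plane it gives the exponent $1/3$ without either of the above restrictions on $F$. We do not expect the exponent to be optimal, and we prove no lower bound on the number of highways.

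The starting point is the work of Andjel and Vares \cite{AV} on escape strategies. There, a runner who gains a lead along a geodesic of the pursuer keeps it. Also, building on \cite{BK}, an optimal path is held fixed while passage times are modified in a way that respects it, which shows that geodesics contain a positive proportion of slow edges. We use these slow edges to {\it create} a lead. Suppose that a vertex $v$ serves a distant destination. We speed up a small random fraction of the edges around the vertices served by $v$. This cannot take any destination away from $v$, and it gives the route through $v$ a lead which allows it to capture a thick tube. If $v$ served few vertices, the modification is cheap, because few edges are involved. So serving a distant vertex is not much more likely than serving many vertices. This is Proposition \ref{prop}, and a counting argument then finishes the proof.

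Small perturbations spread over many edges are a classical tool \cite{WA,LNP,DEP1,DEP2}, and our exponent corresponds to the lower bound $1/(d+1)$ of Licea, Newman and Piza \cite{LNP} on the wandering exponent. The difficulty here is that the region served by $v$ is random, is changed by the perturbation, and is not known to lie in any thin deterministic set. We therefore make the modification while the region is being discovered. Paying only for the edges selected by an exploration is a device from percolation theory, see \cite{DM}. The comparison of a faster infection with a slower one goes back to H\"aggstr\"om and Pemantle \cite{HP}.

Section \ref{sec2} contains the definitions and the two theorems, together with the proof of the easy part of the first and the deduction of the second from it. Section \ref{sec3} is devoted to Proposition \ref{prop} and to the rest of the proof, and ends with an open problem.

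\section{Preliminaries and results}\label{sec2}

\noindent{\bf Notation and definitions.}

Let $d\ge2$. We write $\|x\|=\max_i|x^i|$ for $x=(x^1,\dots,x^d)$, measure all distances in this norm, and put $\Lambda(x,n)=\{y\in\Z^d\colon\|y-x\|\le n\}$. Paths use nearest neighbor edges and are self-avoiding. The passage times $\tau(e)$ are i.i.d.\ with a distribution $F$ on $[0,\infty)$, and $r$ is the minimum of the support of $F$. The time $t(\pi)$ of a path is the sum of $\tau(e)$ over its edges. For a non-empty set $S\subset\Z^d$, we denote by $t(S,y)$ the infimum of $t(\pi)$ over the paths from a vertex of $S$ to $y$, and a path attaining it is a {\it geodesic from $S$} to $y$. If $S=\{x\}$ we write $t(x,y)$. Every stretch of a geodesic is a geodesic between its own endpoints. An infinite path is a semi-infinite geodesic from $S$ if all its initial stretches are geodesics from $S$.

The letters $C$ and $c$ denote positive constants that depend only on $d$ and $F$ and may change from line to line. Throughout,
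\[
\theta=\frac{d-1}{d+1}.
\]
Let $p_c$ and $\vec p_c$ be the critical probabilities of unoriented and oriented bond percolation on $\Z^d$. The following notion comes from \cite{BK}.

\begin{defin}\label{useful}
Put $p^*=p_c$ if $r=0$, and $p^*=\vec p_c$ if $r>0$. The distribution $F$ is {\it useful} if $F(\{r\})<p^*$.
\end{defin}

Continuous distributions are useful. If $F$ is useful, then $F([0,\delta])<p_c$ for some $\delta>0$, so almost surely every infinite path has infinite time. By K\"onig's lemma,
\begin{equation}\label{finite}
\text{only finitely many paths from a given vertex have time below a given bound.}
\end{equation}
This remains true if finitely many passage times are changed, and it implies that geodesics exist. If $F$ is continuous, there is almost surely just one geodesic from $S$ to each $y$, and we call $y$ a {\it descendant} of each vertex of that geodesic.

\begin{defin}
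We denote by $H_n(S)$ the set of vertices $v$ that lie on some geodesic from $S$ whose last vertex is at distance at least $n$ from $v$. We denote by $\cH$ the set of vertices that lie on some semi-infinite geodesic from the origin.
\end{defin}

The endpoints of highways belong to $\cH$, and $\cH\subset H_n(\{\zero\})$ for all $n$.

\begin{thm}\label{thm1}
\noindent (i) If $F$ is useful, then for every non-empty $S\subset\Z^d$, every $x\in\Z^d$ and every $n\ge2$,
\begin{equation}\label{main}
E\,|H_n(S)\cap\Lambda(x,n)|\le C\,n^{d-\theta}(\log n)^{\kappa},
\end{equation}
where $\kappa=d+4$. If $F$ is continuous, one may take $\kappa=4$.

\noindent (ii) If $F(\{r\})>p^*$, then for every $n\ge1$ there is a set $S$ with
\[
E\,|H_n(S)\cap\Lambda(\zero,n)|\ge c\,n^d.
\]
\end{thm}

\noindent{\bf Proof of part (ii).} Call an edge open if its passage time equals $r$. Suppose that $r>0$, and let $S=\{x\colon x^1+\dots+x^d\le0\}$. An open oriented path that starts where the coordinate sum is zero is a geodesic from $S$. Let $v\notin S$. With a positive probability that does not depend on $v$, there are an infinite open oriented path leaving $v$ and another one leaving $v$ with the reverse orientation, these two events being independent. In that case $v\in H_n(S)$.

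Suppose now that $r=0$, and let $S$ be the complement of $\Lambda(\zero,3n)$. The critical probability of a half-space is $p_c$ (see \cite{G}). So, with a positive probability that does not depend on $v\in\Lambda(\zero,n)$, two infinite open paths leave $v$ and have no other vertex in common. They contain a path of time zero that starts in $S$, visits $v$ and ends at distance $n$ from $v$. \qed

\medskip
Part (i) is proved in Section \ref{sec3}. Our second theorem collects its consequences.

\begin{thm}\label{thm2}
\noindent (i) If $F$ is useful, then almost surely, for all large $n$,
\[
|\cH\cap\Lambda(\zero,n)|\le n^{d-\theta}(\log n)^{d+6}.
\]
Assume in the remaining parts that $F$ is continuous and that $n\ge2$.

\noindent (ii) Let $N(n)$ be the number of vertices at which some semi-infinite geodesic from the origin first reaches $\{x\colon\|x\|=n\}$. Then
\[
E\,N(n)\le C\,n^{d-1-\theta}(\log n)^4.
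\]
In particular $E\,N(n)\le Cn^{2/3}(\log n)^4$ in the plane.

\noindent (iii) For the geodesics from $S=\{x\colon x^d=0\}$, the probability that the origin has a descendant at distance at least $n$ is at most $Cn^{-\theta}(\log n)^4$.

\noindent (iv) Let $S_1,S_2,\dots$ be non-empty random sets, independent of the passage times. Suppose that the forests of geodesics from $S_k$, with edges oriented away from $S_k$, converge in distribution to a translation invariant random oriented graph. In this graph, the probability that an oriented path leads from the origin to distance $n$ is at most $Cn^{-\theta}(\log n)^4$.
\end{thm}

Part (i) bounds the number of highways that meet a sphere on average over the radius. Part (ii) treats every radius, and counts each semi-infinite geodesic only where it first arrives. Part (iv) applies to the geodesic graphs of \cite{BDH} with i.i.d.\ passage times, and gives a rate in the main theorem of that paper.

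\medskip
\noindent{\bf Proof.} Part (i) follows from \eqref{main}, Markov's inequality and the Borel--Cantelli lemma along $n=2^k$.

Let $F$ be continuous, and let $A\subset H_{2n}(S)\cap\Lambda(\zero,n)$ be a set in which no vertex is a descendant of another. For each $v\in A$ take a geodesic from $S$ that visits $v$ and ends at distance at least $2n$ from it. The $n$ vertices that follow $v$ on this geodesic belong to $H_n(S)\cap\Lambda(\zero,2n)$. Different vertices of $A$ have no common descendant, so
\[
|A|\le n^{-1}|H_n(S)\cap\Lambda(\zero,2n)|.
\]
By \eqref{main}, the right side has expectation at most $Cn^{d-1-\theta}(\log n)^4$. For (ii), let $A$ be the set counted by $N(n)$. For (iii), take $A=S\cap H_{2n}(S)\cap\Lambda(\zero,n)$. By invariance under the translations of $S$, we have $E|A|=(2n+1)^{d-1}P(\zero\in H_{2n}(S))$, and the claim follows.

For (iv), the event that an oriented path leads from $v$ to distance $n$ from $v$ depends only on the edges in $\Lambda(v,n)$. Hence \eqref{main} passes to the limit, and we divide by $(2n+1)^d$. \qed

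\section{Basic proposition. Proofs}\label{sec3}

From now on $F$ is useful and $n$ is larger than a constant depending on $d$ and $F$. Until the proof of Theorem \ref{thm1}, the set $S$ is finite and non-empty.

We first choose among geodesics. Fix numbers $\zeta(e)\in(1,2)$, one for each edge, that are linearly independent over the rationals. Give a path $\pi$ the {\it weight}
\[
w(\pi)=\Big(t(\pi),\ \sum_{e\in\pi}\zeta(e)\Big),
\]
and order weights lexicographically. Each edge has a positive weight, and paths with different edge sets have different weights. By \eqref{finite}, exactly one path from $S$ to a given vertex $y$ has minimal weight. We call it the {\it route} to $y$. Routes are geodesics from $S$, and their initial stretches are routes. Let $D(v)$ be the set of vertices whose route visits $v$. Thus $v\in D(v)$, and $y\in D(v)$ implies $D(y)\subset D(v)$. Put
\[
V=\big\lceil n^{1+\theta}(\log n)^{-3}\big\rceil.
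\]
We say that $v$ is {\it deep} if $D(v)$ contains a vertex at distance at least $n$ from $v$, and that $v$ is {\it wide} if $|D(v)\cap\Lambda(v,n)|\ge V$.

\begin{prop}\label{prop}
For every finite non-empty $S$ and every $v\in\Lambda(\zero,2n)$,
\[
P(v\text{ is deep})\le C\,P(v\text{ is wide})+Cn^{-2d}.
\]
\end{prop}

Since there is little room for wide vertices, this will give:

\begin{coro}\label{coro}
The expected number of deep vertices in $\Lambda(\zero,2n)$ is at most $Cn^{d-\theta}(\log n)^4$.
\end{coro}

The proofs use three known facts, which we recall in the next two lemmas.

\begin{lemma}\label{known}
There are constants $a>r$ and $\alpha>0$ such that, for all $x,y\in\Z^d$ and $k\ge1$:

\noindent (a) the probability that some path from $x$ with $k$ edges has time less than $\alpha k$ is at most $Ce^{-ck}$;

\noindent (b) the probability that some geodesic from $x$ to $y$ has fewer than $\alpha\|x-y\|$ edges with $\tau(e)\ge a$ is at most $Ce^{-c\|x-y\|}$.
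\end{lemma}

Part (a) is Proposition 5.8 of \cite{K}, and needs only $F(\{0\})<p_c$. Part (b) is Theorem 2.3 of \cite{AV} when the support of $F$ is unbounded. When the support is bounded, it is the main theorem of \cite{J}, applied to the pattern made of one edge with $\tau(e)\ge a$, for any $a$ strictly between the minimum and the maximum of the support. If $F(\{r\})<p_c$, and so for every continuous $F$, neither theorem is needed: choose $a>r$ with $F([0,a))<p_c$ and apply (a) to the variables $\mathbf 1_{\{\tau(e)\ge a\}}$.

An edge with $\tau(e)\ge a$ will be called {\it slow}. We fix $b\in(r,a)$ and put $p=F([0,b])>0$.

Two vertices are $*$-adjacent if they are at distance one. The {\it hull} $\hat A$ of a finite $*$-connected set $A$ consists of the vertices from which every infinite path meets $A$. It contains $A$ and lies in the smallest rectangular box containing $A$, so its diameter is less than $|A|$. The following is Lemma 2.23 of \cite{K}; see also \cite{T}.

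\begin{lemma}\label{boundary}
Let $A$ be finite and $*$-connected. The set $\partial A$ of vertices outside $\hat A$ that are $*$-adjacent to a vertex of $A$ is connected by nearest neighbor edges.
\end{lemma}

\medskip
\noindent{\bf Regular configurations.} Write $\Lambda=\Lambda(\zero,3n)$ and $m=\lceil C_0\log n\rceil$, where the constant $C_0\ge1$ is chosen in Lemma \ref{regular}.

\begin{defin}
A configuration of passage times is {\it regular} if the following hold.
\begin{itemize}
\item[(R1)] Every geodesic between vertices $x,y\in\Lambda$ with $\|x-y\|\ge m$ has at least $\alpha\|x-y\|$ slow edges.
\item[(R2)] Every path that starts in $\Lambda$ and has $k\ge n$ edges has time at least $\alpha k$.
\item[(R3)] There is a set $\cX\subset\Lambda$ such that $t(x,y)\le m\|x-y\|$ for all $x,y\in\cX$, and such that every path in $\Lambda$ whose endpoints are at distance at least $m$ meets $\cX$.
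\end{itemize}
\end{defin}

Property (R3) takes the place of a moment assumption.

\begin{lemma}\label{regular}
If $C_0$ is large enough, the configuration is regular with probability at least $1-n^{-2d}$.
\end{lemma}

\noindent{\bf Proof.} By Lemma \ref{known} and a union bound, each of (R1) and (R2) fails with probability at most $n^{-2d}/3$ when $C_0$ is large.

For (R3), call a vertex black if all its $2d$ edges have passage time at most $M$, and white otherwise. A {\it cluster} is a maximal $*$-connected set of white vertices. A given vertex belongs to at most $K^k$ $*$-connected sets of size $k$, where $K$ depends only on $d$. Each such set contains at least $k/2$ vertices of the same parity, and their colors are independent. We can therefore fix $M$ so that, for all $k\ge1$, a given vertex lies in a cluster of size at least $k$ with probability at most
\[
K^k\big(2d\,F((M,\infty))\big)^{k/2}\le e^{-k}.
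\]
In particular all clusters are finite. If the hull of a cluster of size $k$ contains $y$, then the cluster meets $\Lambda(y,k)$. So the probability that a cluster of size at least $k_0$ has a hull that meets $\Lambda$ is at most
\[
|\Lambda|\sum_{k\ge k_0}(2k+1)^de^{-k}.
\]
This is at most $n^{-2d}/3$ for $k_0=\lceil C_1\log n\rceil$ with $C_1$ large. Suppose that there is no such cluster. Let $\cX$ be the set of vertices of $\Lambda$ that lie in no hull, and take $C_0$ so large that $m\ge k_0$ and $m\ge d\,3^dMk_0$.

Let $x,y\in\cX$, and join them by a path $\pi$ in $\Lambda$ with at most $d\|x-y\|$ edges. Both are black. We go from $x$ to $y$ through black vertices as follows. Suppose that we have reached the vertex $z\ne y$ of $\pi$. If the next vertex of $\pi$ is black, we step to it. Otherwise that vertex belongs to a cluster $A$, and we let $z'$ be the vertex that follows the last visit of $\pi$ to $A$. Now $z$ is joined to $x$, and $z'$ to $y$, without meeting $A$. Since $x,y\notin\hat A$, both $z$ and $z'$ belong to $\partial A$. This set is black, has at most $3^dk_0$ vertices, and is connected by Lemma \ref{boundary}, so we move from $z$ to $z'$ within it. Each move advances along $\pi$ and takes time at most $3^dMk_0$. Hence $t(x,y)\le m\|x-y\|$.

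Now let $\pi$ be a path in $\Lambda$ that avoids $\cX$, and let $\hat A$ be a hull of largest size among those that it meets. We claim that $\pi\subset\hat A$, so that the diameter of $\pi$ is less than $k_0\le m$. If not, $\pi$ has neighboring vertices $z\in\hat A$ and $z'\notin\hat A$, and necessarily $z\in A$. Since $z'\notin\cX$, it lies in the hull of another cluster $A'$. The set of vertices within distance one of $A$ is connected by nearest neighbor edges, contains $z'$ and is disjoint from $A'$. It is therefore contained in the hull of $A'$. Every infinite path from $\hat A$ meets $A$, and hence meets $A'$. Thus the hull of $A'$ contains $\hat A\cup\{z'\}$, against the choice of $A$. \qed

\begin{lemma}\label{count}
In a regular configuration, no geodesic has more than $Cn\log n$ vertices in $\Lambda(\zero,2n)$.
\end{lemma}

\noindent{\bf Proof.} Let $\pi$ be the stretch of the geodesic between its first and last visits to $\Lambda(\zero,2n)$. By (R3), when $\pi$ is followed from either end, it cannot reach distance $m$ from that end without meeting $\cX$. So all but at most $2(2m+1)^d$ of its vertices lie between its first and last visits to $\cX$. If there are such visits, the stretch between them is a geodesic of time at most $6nm$. By (R2) it has at most $\max\{n,6nm/\alpha\}$ edges. \qed

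\medskip
\noindent{\bf The modification.} Put
\[
s=\big\lfloor(n/m^2)^{1/(d+1)}\big\rfloor,\qquad c_1=\frac{\alpha p\,(a-b)}5,\qquad \eps=\frac{3ms}{c_1n}.
\]
For large $n$ we have $m\le s\le n/10$ and $\eps<1$. The quantity $ns^{d-1}/m$ is of order $n^{1+\theta}(\log n)^{-1-2\theta}$, and $1+2\theta<3$. Hence
\begin{equation}\label{param}
V\le\frac{ns^{d-1}}{20m}\qquad\text{and}\qquad \eps^2V\le\frac{Cms^{d+1}}n\le\frac C{\log n}.
\end{equation}

Let $\tau^*$ be an independent copy of the configuration $\tau$. Independently for each edge, and independently of $\tau$ and $\tau^*$, set
\[
\tau'(e)=\begin{cases}\min\{\tau(e),\tau^*(e)\}&\text{with probability }\eps,\\ \tau(e)&\text{otherwise.}\end{cases}
\]
The minimum of two independent variables with law $F$ has a density at most $2$ with respect to $F$. So the law $F'$ of $\tau'(e)$ has a density $g$ with respect to $F$, and
\begin{equation}\label{density}
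|g-1|\le\eps.
\end{equation}

To decide where $\tau'$ replaces $\tau$, we use Dijkstra's algorithm, which {\it settles} the vertices one at a time. The vertices of $S$ come first, in a fixed order. Whenever a vertex is settled, we {\it read}, in a fixed order, the passage times of the edges that join it to unsettled vertices. Once $S$ is exhausted, each step considers the paths made of the route to a settled vertex followed by one edge to an unsettled vertex. The one of least weight is the route to its last vertex, and that vertex is settled. By \eqref{finite} every vertex is eventually settled, so every edge is read exactly once. The route to a vertex is known at the moment it is settled, before its remaining edges are read.

Fix $v$. We call {\it favored} the first $V$ vertices of $D(v)\cap\Lambda(v,n)$ to be settled, or all of them if there are fewer. An edge is favored if it is read when a favored vertex is settled. There are at most $2dV$ favored edges, and whether an edge is favored is determined by the values read before it.

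Now run the algorithm with one change: when an edge is favored {\it in this run}, read $\tau'(e)$ instead of $\tau(e)$. Define $\tilde\tau(e)=\tau'(e)$ on the favored edges of this run, and $\tilde\tau(e)=\tau(e)$ on all others. Then $\tilde\tau$ differs from $\tau$ on finitely many edges, so it satisfies \eqref{finite}, and the run is exactly the ordinary run of the algorithm on $\tilde\tau$. Moreover $\tau'\le\tilde\tau\le\tau$. Quantities computed from $\tilde\tau$ carry a tilde.

The next two lemmas say that the modification is cheap and that it can only help $v$.

\begin{lemma}\label{cost}
$P(v\text{ is wide for }\tilde\tau)\le C\,P(v\text{ is wide for }\tau)+Cn^{-2d}$.
\end{lemma}

\noindent{\bf Proof.} Let $\xi_1,\xi_2,\dots$ be the successive values read in a run, and let $I_k$ be the indicator that the $k$-th edge read is favored. That edge and $I_k$ are functions of $\xi_1,\dots,\xi_{k-1}$, and whether $v$ is wide is a function of the whole sequence. These functions are the same for the two runs. No edge is read twice. So in the run on $\tau$ the $\xi_k$ are i.i.d.\ with law $F$, while in the modified run the conditional law of $\xi_k$ given the past is $F'$ if $I_k=1$ and $F$ if $I_k=0$. The law of $(\xi_1,\dots,\xi_k)$ in the modified run therefore has density
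\[
Z_k=\prod_{i\le k}g(\xi_i)^{I_i}
\]
with respect to its law in the run on $\tau$. Since $\sum_iI_i\le2dV$, the martingale $(Z_k)$ is bounded, and its limit $Z$ is the density for the whole sequence.

Let $q=\log n\ge2$ and $\lambda=\int g^q\,dF\ge1$. By \eqref{density} and Hoeffding's lemma,
\[
\lambda\le\int e^{q(g-1)}\,dF\le e^{q^2\eps^2/2}.
\]
In the run on $\tau$, the sequence $Z_k^q\,\lambda^{-(I_1+\dots+I_k)}$ is a martingale of mean one. Hence $EZ^q\le\lambda^{2dV}$, and by \eqref{param}
\[
(EZ^q)^{1/q}\le e^{dq\eps^2V}\le C.
\]
Write $u=P(v\text{ is wide for }\tau)$. H\"older's inequality gives
\[
P(v\text{ is wide for }\tilde\tau)\le Cu^{1-1/q}.
\]
If $u\ge n^{-4d}$, then $u^{1-1/q}\le e^{4d}u$. Otherwise $u^{1-1/q}\le u^{1/2}\le n^{-2d}$. \qed

\begin{lemma}\label{monotone}
The set $\tilde D(v)$ contains $D(v)$, and it contains every vertex $y$ such that $\tilde t(S,y)<t(S,y)$.
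\end{lemma}

\noindent{\bf Proof.} Let $y\notin\tilde D(v)$, and let $\tilde\pi$ be the route to $y$ for $\tilde\tau$. No vertex of $\tilde\pi$ belongs to $\tilde D(v)$, whereas every favored edge of the modified run has an endpoint in $\tilde D(v)$. So $\tilde\tau=\tau$ on $\tilde\pi$. For any path $\pi$ from $S$ to $y$,
\[
w(\tilde\pi)=\tilde w(\tilde\pi)\le\tilde w(\pi)\le w(\pi).
\]
Thus $\tilde\pi$ is also the route to $y$ for $\tau$. It follows that $y\notin D(v)$ and that $\tilde t(S,y)=t(S,y)$. \qed

\medskip
\noindent{\bf Proof of Proposition \ref{prop}.}

We condition on $\tau$, and suppose that it is regular and that $v$ is deep for it. Some route visits $v$ and later reaches distance $n$ from $v$. Choose one by a fixed rule depending only on $\tau$, and let $\gamma$ be its stretch from $v$ to the first subsequent vertex at distance $n$ from $v$. Then
\[
\gamma\subset D(v)\cap\Lambda(v,n)\subset\Lambda.
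\]
Cut $\gamma$ at its first vertex at distance $\lfloor n/2\rfloor$ from $v$, into an initial part $\gamma_1$ and a final part $\gamma_2$.

By (R1), $\gamma_1$ has at least $\alpha\lfloor n/2\rfloor$ slow edges. Given $\tau$, each of them independently satisfies $\tau'(e)\le b$ with probability $\eps p$. Since $\eps n\to\infty$, Chebyshev's inequality shows that, with conditional probability at least $1/2$, this happens for at least $\alpha p\eps n/5$ of them. In that case
\begin{equation}\label{lead}
\sum_{e\in\gamma_1}\big(\tau(e)-\tau'(e)\big)\ge c_1\eps n=3ms.
\end{equation}
We claim that \eqref{lead} forces $v$ to be wide for $\tilde\tau$.

Suppose that \eqref{lead} holds and that $v$ is not wide for $\tilde\tau$. Then every vertex of $\tilde D(v)\cap\Lambda(v,n)$ is favored in the modified run. By Lemma \ref{monotone} this includes all the vertices of $\gamma$. An edge is read when the first of its endpoints is settled, so all the edges of $\gamma$ are favored, and $\tilde\tau=\tau'$ on $\gamma$. For $z\in\gamma_2$, the route to $z$ for $\tau$ contains $\gamma_1$. Evaluating its time with $\tilde\tau$ gives
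\[
\tilde t(S,z)\le t(S,z)-3ms.
\]
This is the lead. If $z\in\gamma_2\cap\cX$ and $y\in\cX\cap\Lambda(z,s)$, then $t(z,y)\le ms$ by (R3), and so
\[
\tilde t(S,y)\le\tilde t(S,z)+t(z,y)\le t(S,y)+2t(z,y)-3ms<t(S,y).
\]
By Lemma \ref{monotone} again,
\begin{equation}\label{capture}
\cX\cap\Lambda(z,s)\subset\tilde D(v)\qquad\text{for all }z\in\gamma_2\cap\cX.
\end{equation}

It remains to count these vertices. For $0\le j<\lfloor n/(10s)\rfloor$ let $\rho_j=\lfloor n/2\rfloor+5sj$, so that $\rho_j\le n-5s$. The path $\gamma_2$ has a vertex $x_j$ at distance $\rho_j$ from $v$, and it ends at distance at least $5s\ge m$ from $x_j$. By (R3) there is $z_j\in\gamma_2\cap\cX$ with $\|z_j-x_j\|\le m\le s$. The distances from $v$ of the vertices of $\Lambda(z_j,s)$ lie in $[\rho_j-2s,\rho_j+2s]$. These boxes are therefore disjoint and contained in $\Lambda(v,n)$. Each of them contains
\[
(2s+1)^{d-1}\Big\lfloor\frac{2s+1}{m+1}\Big\rfloor\ge\frac{s^d}m
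\]
vertex-disjoint straight paths with $m$ edges, and each of these paths meets $\cX$ by (R3). From \eqref{capture} and \eqref{param},
\[
|\tilde D(v)\cap\Lambda(v,n)|\ge\Big\lfloor\frac n{10s}\Big\rfloor\frac{s^d}m\ge\frac{ns^{d-1}}{20m}\ge V.
\]
This contradicts our assumption and proves the claim.

Averaging over $\tau$ and using Lemma \ref{regular}, we obtain
\[
P(v\text{ is wide for }\tilde\tau)\ge\tfrac12\big(P(v\text{ is deep for }\tau)-n^{-2d}\big).
\]
Lemma \ref{cost} completes the proof. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{coro}.}

Let $W$ be the number of wide vertices in $\Lambda(\zero,2n)$. Count the pairs $(v,y)$ with $v\in\Lambda(\zero,2n)$ and $y\in D(v)\cap\Lambda(v,n)$. There are at least $VW$ of them. In each pair, $y\in\Lambda$ and $v$ lies on the route to $y$. So in a regular configuration Lemma \ref{count} gives $VW\le|\Lambda|\,Cn\log n$. Therefore
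\[
EW\le\frac{Cn^{d+1}\log n}V+Cn^d\,n^{-2d}\le Cn^{d-\theta}(\log n)^4.
\]
Now sum Proposition \ref{prop} over $v\in\Lambda(\zero,2n)$. \qed

\medskip
\noindent{\bf Proof of part (i) of Theorem \ref{thm1}.}

By adjusting $C$ and translating $S$, we may assume that $n$ is large and that $x=\zero$. We may also assume that $S$ is finite. Indeed, a geodesic from $S$ is a geodesic from $S\cap\Lambda(\zero,k)$ for all large $k$, and Fatou's lemma applies.

If $F$ is continuous, then almost surely every geodesic from $S$ is a route. So $H_n(S)$ is the set of deep vertices, and Corollary \ref{coro} gives \eqref{main} with $\kappa=4$.

In general one more modification is needed to break ties. For an edge $e$, let $A_e$ be the event that $e$ is slow and lies on a geodesic from $S$ to some vertex $y$ at distance at least $n$ from both endpoints of $e$. Replace $\tau(e)$ by the independent copy $\tau^*(e)$, which does not change the law of the configuration. On $A_e\cap\{\tau^*(e)\le b\}$, this strictly lowers $t(S,y)$ and does not affect the paths that avoid $e$. In the new configuration every geodesic from $S$ to $y$ thus uses $e$. In particular the route to $y$ does, and both endpoints of $e$ are deep. Hence, for either endpoint $z$ of $e$,
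\begin{equation}\label{ties}
p\,P(A_e)\le P(z\text{ is deep}).
\end{equation}

Let the configuration be regular, and let $v\in H_{2n}(S)\cap\Lambda(\zero,n)$. Take a geodesic from $S$ that visits $v$ and ends at distance at least $2n$ from it. By (R1), its stretch from $v$ to the first subsequent vertex at distance $m$ from $v$ contains a slow edge $e$. Both endpoints of $e$ lie in $\Lambda(v,m)\subset\Lambda(\zero,2n)$, and $A_e$ occurs because $2n-m\ge n$. A given edge arises in this way from at most $(2m+1)^d$ vertices $v$. By Lemma \ref{regular}, \eqref{ties} and Corollary \ref{coro},
\begin{align*}
E\,|H_{2n}(S)\cap\Lambda(\zero,n)|&\le(2m+1)^d\sum_{e\subset\Lambda(\zero,2n)}P(A_e)+Cn^{-d}\\
&\le Cn^{d-\theta}(\log n)^{d+4}.
\end{align*}
Since $S$ is arbitrary, the same bound holds for every translate of the box. We apply it with $\lfloor n/2\rfloor$ in place of $n$, and cover $\Lambda(\zero,n)$ by $3^d$ boxes of that radius. This proves \eqref{main}. \qed

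\bigskip
\noindent{\bf An open problem.} If geodesics of length $n$ wander a distance $n^\xi$, one expects highways to have density $n^{-(d-1)\xi}$. In the plane this would make $N(n)$ of order $n^{1/3}$, against the bound $n^{2/3}(\log n)^4$ obtained here. In \eqref{capture} a lead of size $L$ is converted into a tube of width about $L$, by the triangle inequality alone. Small changes of direction should cost much less than that. Can this be used, without information on the limit shape, to raise the exponent $\theta$?

\end{document}
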